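\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\I}{\mathrm{i}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\bd}{\boldsymbol{d}}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\bone}{\boldsymbol{1}}
\newcommand{\scA}{\mathcal{A}}
\newcommand{\scB}{\mathcal{B}}
\newcommand{\scC}{\mathcal{C}}
\newcommand{\scD}{\mathcal{D}}
\newcommand{\scE}{\mathcal{E}}
\newcommand{\scF}{\mathcal{F}}
\newcommand{\scG}{\mathcal{G}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\scP}{\mathcal{P}}
\newcommand{\scQ}{\mathcal{Q}}
\newcommand{\scU}{\mathcal{U}}
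\newcommand{\scX}{\mathcal{X}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Ebar}{\overline{\scE}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\Res}{Res}

\title[Stability conditions for Calabi-Yau complete intersections]
{Hypergeometric families of stability conditions for
Calabi-Yau complete intersections in weighted projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the periods of the mirror of a smooth Calabi-Yau complete
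intersection $Y$ in a weighted projective space are the central charges of
a holomorphic family of Bridgeland stability conditions on $Y$, defined on the
universal cover of the whole stringy K\"ahler moduli space. The monodromy of the
family is generated by the tensor product with $\scO_Y(1)$ and the spherical
twist along $\scO_Y$, and skyscraper sheaves are stable near the large volume limit.
\end{abstract}

\maketitle

\section{Introduction}

Fix positive integers $q_0,\dots,q_N$ and $d_1,\dots,d_r$ with the same sum $Q$.
Let $\iota\colon Y\to\bP=\bP(q_0,\dots,q_N)$ be a smooth complete intersection
$W_1=\dots=W_r=0$ with $\deg W_k=d_k$. We regard $\bP$ as a stack, and assume
that $Y$ is a variety of dimension $n=N-r\ge1$. The periods of the mirror family satisfy
\begin{equation}\label{eq:hge}
 \Big[\prod_{\nu=0}^N\prod_{a=0}^{q_\nu-1}(q_\nu\theta_t-a)
 -t\prod_{k=1}^r\prod_{b=1}^{d_k}(d_k\theta_t+b)\Big]I=0,
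 \qquad\theta_t=t\frac{\partial}{\partial t}.
\end{equation}
The singular points are the large volume limit $0$, the conifold point
$\lambda=\prod q_\nu^{q_\nu}/\prod d_k^{d_k}$, and $\infty$.
The \emph{stringy K\"ahler moduli space} is $M=\bC\setminus\{0,\lambda\}$. We
identify the half-plane $\Re\log t<\log\lambda$ with an open subset of its
universal cover $\Mt$. For $E\in D^b\coh Y$ with $[\iota_*E]=\sum_jc_j[\scO_\bP(j)]$, the series
\begin{equation}\label{eq:Z}
 Z_t(E)=\sum_{s\le0}\Res_s\ \prod_\nu\Gamma(q_\nu s)\prod_k\Gamma(1-d_ks)\,
 e^{\pi\I Qs}\,t^{-s}\sum_jc_je^{2\pi\I js}
\end{equation}
solves \eqref{eq:hge} and continues to $\Mt$. This is the exact central charge
of $E$ (cf.\ \cite{HR,Ir}).

Following an idea of Kontsevich, Horja \cite{Ho}, Golyshev \cite{Go}, and
Tanab\'e and Ueda \cite{TU} matched the monodromy of \eqref{eq:hge} with the action of
autoequivalences on the Grothendieck group. The explanation expected for this match
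is that $Z_t$ underlies a stability condition for every $t\in\Mt$, and that the
autoequivalences are the monodromy of this family. This is the $\Pi$-stability
conjecture of Douglas, Aspinwall and Bridgeland \cite{Do,As,Br2}
(see also \cite[Section 3.2]{To}). Let $\Stab(Y)$ be the space of stability conditions with the
support property on the numerical Grothendieck group. Let $g_0$ and $g_\lambda$ be
the deck transformations given by the counterclockwise loops around $0$ and $\lambda$
based on the interval $(0,\lambda)$.

\begin{theorem}\label{th:main}
There is a holomorphic map $\Mt\to\Stab(Y)$, $t\mapsto\sigma_t$, such that
\begin{enumerate}
\item the central charge of $\sigma_t$ is $Z_t$,
\item $\sigma_{g_0t}=\sigma_t\otimes\scO_Y(1)$ and
$\sigma_{g_\lambda t}=T_{\scO_Y}\sigma_t$, where $T_{\scO_Y}$ is the spherical twist, and
\item all skyscraper sheaves are stable of the same phase if $\Re\log t\ll0$.
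\end{enumerate}
\end{theorem}

In particular, one obtains the conjectured map from $M$ to
$\Aut(D^b\coh Y)\backslash\Stab(Y)/\bC$. We do not claim that this map is injective.
The proof gives a similar result for the ambient space. Put
\[
 F(\tau)=\sum_{s\le0}\Res_s\prod_\nu\Gamma(q_\nu s)\,e^{-s\tau},\qquad
 Z^\bP_\tau(\scO_\bP(j))=F(\tau-2\pi\I j).
\]

\begin{theorem}\label{th:P}
The central charges $Z^\bP_\tau$, $\tau\in\bC$, underlie a holomorphic family
$\sigma^\bP_\tau$ of stability conditions on $D^b\coh\bP$ such that
$\sigma^\bP_{\tau+2\pi\I}=\sigma^\bP_\tau\otimes\scO_\bP(1)$.
\end{theorem}

Stability conditions on K3 surfaces were described by Bridgeland \cite{Br3}, and the analogue of
Theorem \ref{th:main} for the local projective plane is due to Bayer and Macr\`i \cite{BM}.
Li \cite{Li} recently constructed stability conditions on all smooth projective
varieties, and prescribed large volume charges on threefolds are realized in \cite{OA2}.
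A stability condition at the Gepner point $t=\infty$ is constructed in \cite{OA1} for the quintic,
and by Aravena, Liu and Tevelev \cite{ALT} for hypersurfaces in projective spaces.
These constructions concern the two ends of $M$, and we do not use them.
A general complete intersection has no Gepner point: for
two cubics in $\bP^5$, for instance, the monodromy at infinity has infinite order.

We work on the total space of $\bigoplus_k\scO_\bP(-d_k)$, whose central charges give all $Q$
solutions of \eqref{eq:hge}, including those whose meaning was left open in \cite{TU}.
They are Laplace transforms of $Z^\bP_\tau$, as in the quantum Lefschetz theorem \cite{CG},
and the main step is to carry out this transform on stability conditions. We
introduce auxiliary parameters $a$, construct the family for large $a$ from
semiorthogonal decompositions in the spirit of \cite{HJR}, and fill in $a=0$ by a theorem of Hartogs type.

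Section \ref{sc:est} contains the estimates behind this filling.
Sections \ref{sc:glue} and \ref{sc:prod} give two constructions of stability conditions, which are
combined in Section \ref{sc:laplace} to perform the Laplace transform.
Theorem \ref{th:P} is deduced in Section \ref{sc:P}, the monodromy at $\lambda$
is computed in Section \ref{sc:conifold}, and we pass to $Y$ in Section \ref{sc:Y}.

\section{Holomorphic families of stability conditions}\label{sc:est}

All stability conditions $\sigma=(Z,\scP)$ have the support property with respect to a lattice of
finite rank, which is the Grothendieck group unless the category is $D^b\coh Y$.
We write $\phi^\pm(E)$ for the extreme phases of the Harder-Narasimhan (HN) factors,
$m(E)$ for the mass, and $\dd$ for the distance between slicings \cite{Br1}.
The stability condition $e^c\sigma$ has central charge $e^cZ$ and phases raised by $\Im c/\pi$. Put
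\[
 \|U\|_\sigma=\sup_{E\text{ semistable}}|U(E)|/|Z(E)|=\sup_{E\neq0}|U(E)|/m(E).
\]
The \emph{speed} of a family is $\|Z'\|_\sigma$. It defines the length of a path and a distance
$\dist$. A \emph{lift} of a family of central charges is a continuous
family of stability conditions with these central charges. The following facts are used freely.
\begin{itemize}
\item Two stability conditions with the same central charge and $\dd<1$ are equal,
and a lift over a connected space is determined by one value \cite{Br1}.
\item The mass is subadditive in exact triangles \cite{Ik}.
\item Along a path of length $l$, the numbers $\pi\phi^\pm(E)$, $\log m(E)$ and $\log\|U\|$ change by at most $l$.
Indeed, the HN factors of $E$ along the path have finitely many classes, and the
speed bounds the derivative of $\log Z$ on each of them.
\item In a holomorphic family, $\phi^+(E)$ and $-\phi^-(E)$ are subharmonic. Indeed, a stable
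subobject of the first HN factor remains stable nearby, and its phase is a harmonic minorant of $\phi^+(E)$.
\item If a quadratic form is non-negative on semistable objects, then a path of central charges
on whose kernels it is negative definite lifts, and the form remains non-negative
on semistable objects \cite[Theorem 1.2]{Ba}.
\end{itemize}

\begin{lemma}\label{lm:disc}
Let $D\subset\bC$ be an open disc, and let $\sigma$ be a lift of $Z_w=U+wV$ at one point of $D$.
The lift extends to $D$ if and only if $Z_w(E)\ne0$ for all $w\in D$ and all $\sigma$-semistable $E$.
\end{lemma}

\begin{proof}
After a M\"obius transformation and a rescaling, $D$ is the unit disc and $\sigma$ lies over $0$.
The condition says that $q=|U|^2-|V|^2$ is non-negative on semistable objects. Assume this, and let
$q_0=C|U|^2-\|\cdot\|^2$ be a form given by the support property. As $q=(|w|^2-1)|V|^2$ on
$\ker Z_w$, the form $q_0+cq$ is negative definite on these kernels for $w$ in a given compact subset of $D$
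and all large $c$. Hence the lift extends. Letting $c\to\infty$, we see that the condition holds
at every point of $D$.

Suppose conversely that the lift extends, but $\rho=1/\|V\|_\sigma<1$. The zeros of the
functions $Z_w(E)$ with $E$ $\sigma$-semistable have a point $w^*$ with $|w^*|=\rho$ in their closure.
Since $\|V\|$ is bounded near $w^*$, there are $\eps>0$ and $w_1\in[0,w^*)$ such that no object semistable at $w_1$ has a zero
in $\{|w-w^*|<\eps\}$. By the first part, none has a zero in $\{|w|<\rho\}$.
The union of these two sets contains an open disc containing $[0,w^*]$. The first part applied to
this disc contradicts the choice of $w^*$.
\end{proof}

Thus the ball $\|U-Z\|_\sigma<1$ lifts. We call its points the \emph{deformations} of $\sigma$.
It follows that a path of finite length has a limit.

\begin{lemma}\label{lm:tangent}
Suppose that an affine map $\Phi$ from $\bC^\mu$ to the space of central charges lifts on a domain $\Omega$
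with smooth boundary near $p\in\partial\Omega$. If the complex tangent hyperplane $H$ at $p$ meets $\Omega$ arbitrarily
close to $p$, then the lift extends across $p$.
\end{lemma}

\begin{proof}
Take $c$ on the inner normal close to $p$, the ball $B$ with center $c$ and $p\in\partial B$, and a
slightly larger concentric ball $B'$. Every point of $\Omega\cap B'$ lies, together with $c$, in a round disc
contained in $\Omega$ and in a complex line. By Lemma \ref{lm:disc}, the affine functions
$\Phi(\cdot)(E)/\Phi(c)(E)$ with $E$ semistable at $c$ have no zeros in $\Omega\cap B'$. They form a bounded
family, and their limits have no zeros there either. A limit vanishing at $p$ would vanish on $H$,
which is impossible. Hence all the zeros stay away from $\overline B$, and Lemma \ref{lm:disc} applied
to the lines through $c$ lifts $\Phi$ on a larger ball.
\end{proof}

Let $\frakm$ be the maximal ideal of $\bC[x]/(x^\mu)$, $\mu\ge3$, and write its elements as $wx+s$ with $s\in\frakm^2$.

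\begin{lemma}\label{lm:sweep}
For every $\eps>0$ there is $L$, depending only on $\eps$ and $\mu$, with the following property.
If an affine map from $1+\frakm$ to a space of central charges lifts on
$\{e^{wx+s}\mid|w|<L+1,\ |s|<\eps\}$, then the lift extends along $\{1+wx\mid|w|<2\}$.
\end{lemma}

\begin{proof}
Put $\varphi=\log|s|^2+\kappa|w|^2$ and $\Omega_c=\{e^{wx+s}\mid|w|<L,\ \varphi<c\}$.
Choose $c_1$ so that $\Omega_{c_1}$ contains the desired disc whenever $\kappa\le1$ and $L>2$. Define $\kappa$ by
$\kappa L^2=c_1-2\log\eps+1$. For $c\le c_1$, the part of $\overline\Omega_c$ near $|w|=L$ lies in the given tube,
and so does all of $\Omega_c$ if $c\ll0$. We can therefore increase $c$ up to $c_1$, provided that Lemma \ref{lm:tangent} applies at
all points $e^y$, $y=wx+s$, with $|w|\le L$ and $\varphi=c\le c_1$.

Suppose that it does not apply at $e^y$. For $\xi=\xi_1x+\xi'$ put $N(\xi)=|\xi'|^2/|s|^2+\kappa|\xi_1|^2$.
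The concavity of the logarithm gives $\varphi(y+\xi)\le\varphi(y)+2\Re\partial\varphi(\xi)+N(\xi)$.
The tangent hyperplane consists of the points $e^y(1+\xi)$ with $\partial\varphi(\xi)=0$,
and $\log(1+\xi)=\xi-\xi^2/2+\cdots$. Hence $|\partial\varphi(\xi^2)|\le N(\xi)$, and by polarization
\[
 |\partial\varphi(\xi\eta)|^2\le N(\xi)N(\eta)\qquad(\xi,\eta\in\ker\partial\varphi).
\]
Take $\xi=x-\kappa\overline ws$, for which $N(\xi)=\kappa^2|w|^2+\kappa$ tends to $0$ as $L\to\infty$.
The functional $v=|s|\,\partial\varphi$ has norm $1$ on $\frakm^2$, and $v(x)\to0$.
If the lemma fails for arbitrarily large $L$, we get in the limit a functional $v\ne0$ on $\frakm$ whose kernel contains $x$
and is stable under multiplication by $x$. This is absurd.
\end{proof}

\begin{proposition}\label{pr:schwarz}
Let $\sigma_w$ be a holomorphic family on the unit disc, and assume either that
\begin{enumerate}
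\item[(a)] $\dd(\sigma_w,\sigma_{w'})\le K$ for all $w$ and $w'$, or that
\item[(b)] $Z^{(\mu)}=\sum_{k<\mu}b_k(w)Z^{(k)}$ for holomorphic functions with $|b_k|\le K$.
\end{enumerate}
Then the speed at $0$ is bounded by a constant depending only on $K$ and $\mu$, and not on the category.
\end{proposition}

\begin{proof}
Otherwise we rescale as in Brody's lemma \cite{Bro}. We shrink the disc slightly, and magnify
near a point where the product of the speed and the distance to the boundary is maximal. This gives families on discs
$|w|\le\rho$, $\rho\to\infty$, with speed at most $2$ everywhere and equal to $1$ at $0$.

In case (a), choose $E$ semistable at $0$, say of phase $0$, with $|Z'(E)/Z(E)|\ge1/2$.
The subharmonic functions $\phi^+(E)$ and $-\phi^-(E)$ are at most $\min(|w|,K)$. For $\eta=1/100$,
they are at most $\eta+K\log(|w|/\eta)/\log(\rho/\eta)$ on $\eta\le|w|\le\rho$, and so at most
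$2\eta$ on $|w|\le1$ when $\rho$ is large. Then $|\Im\log Z(E)|\le2\pi\eta$ on the unit disc, which
gives $|Z'(E)/Z(E)|\le4\pi\eta$ at $0$, a contradiction.

In case (b) the rescaled $b_k$ tend to $0$, and we may assume $\mu\ge3$ by differentiating the equation on a smaller disc.
Cauchy's inequality bounds $\|Z^{(k)}(w)\|_{\sigma_w}$ by a universal constant. Define a linear map by
$\Phi(x^k)=Z^{(k)}(0)$ for $k<\mu$. Since $Z^{(\mu)}\to0$, we have
$\|\Phi(x^ke^{wx})-Z^{(k)}(w)\|_{\sigma_w}\to0$ uniformly on bounded sets. Deforming $\sigma_w$, we lift $\Phi$
on the tube of Lemma \ref{lm:sweep}, with a universal $\eps$. Hence $Z(0)+wZ'(0)$ lifts for $|w|<2$,
and the speed at $0$ is at most $1/2$ by Lemma \ref{lm:disc}.
\end{proof}

\begin{corollary}\label{cr:hartogs}
Let $Z_{s,z}$ be continuous on $[0,1]\times\{|z|\le1\}$ and holomorphic in $z$. A lift on
$\{s=0\}\cup\{|z|=1\}$ extends to the whole cylinder.
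\end{corollary}

\begin{proof}
By compactness, the lift extends to a collar of $\{|z|=1\}$, and the set of $s_0$ such that it extends to $\{s\le s_0\}$ is open.
Suppose that it extends to $\{s<s_0\}$. By the maximum principle for $\phi^+$ and $-\phi^-$, all the slicings
are within a bounded distance of each other. Proposition \ref{pr:schwarz}(a) shows that each point is joined to the collar by a
radial path of bounded length. Hence the norms $\|\cdot\|_\sigma$ are uniformly bounded, and deformations reach $s=s_0$.
\end{proof}

\section{Gluing along semiorthogonal decompositions}\label{sc:glue}

The aim of this section is to construct stability conditions whose central charges on the components of a
semiorthogonal decomposition grow like distinct exponentials. From now on, $\Hom^k(E,F)=0$ for $k\ll0$ in all our categories.

We say that $\sigma$ is of \emph{finite type} if every semistable $E$ of phase in $(0,1]$ is an iterated extension of at most
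$Cm(E)$ objects from a fixed finite set. This property is preserved along paths. An exact functor between categories
with stability conditions of finite type multiplies masses by a bounded factor.

Let $\sigma_i$ be stability conditions on the components $\scB_i$ of a semiorthogonal decomposition. If
$\Hom^{\le1}(\scP_i(\phi),\scP_j(\phi'))=0$ whenever $i\ne j$ and $\phi'\le\phi$, then
$\bigoplus_i\scP_i(\phi)$ defines a stability condition, which we call their \emph{direct sum}. For $\sigma_i$ of finite type, this
vanishing holds once the phases on each component are raised sufficiently relative to the preceding ones.

Now let $i_*\colon\scA\to\scC$ be admissible with quotient $j^*\colon\scC\to\scB$.
Stability conditions $\sigma_\scA$ and $\sigma_\scB$ give $t$-structures \cite{BBD}: the aisle
$\scQ(>\alpha)$ consists of those $F$ for which $j^*F$ and $i^*F$ have phases $>\alpha$, and $\scQ(\le\alpha)$ of those
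for which $j^*F$ and $i^!F$ have phases $\le\alpha$. A \emph{gluing} is a stability condition with central charge
$Z=Z_\scA i^*+Z_\scB j^*$ such that $\scP(\phi)\subset\scQ(\phi-\frac1{10},\phi+\frac1{10}]$ for all $\phi$.
It is unique, since two gluings have $\dd\le1/5$.

\begin{lemma}\label{lm:glue}
There is a universal $\eps_0>0$ such that, along any path of pairs $(\sigma_\scA,\sigma_\scB)$ satisfying
$m_\scA(i^*j_*B)\le\eps_0m_\scB(B)$ for all $B$, a gluing at one point extends continuously to gluings at all points. They satisfy
$\|U\|\le2\max(\|Ui_*\|_{\sigma_\scA},\|Uj_!\|_{\sigma_\scB})$.
\end{lemma}

\begin{proof}
Put $\kappa=1/100$. Let $0\ne F\in\scQ(\alpha,\beta]$ with $\beta-\alpha\le1/2$, and put $G=i^*j_*j^*F$. Take cohomology of the triangle
$i^!F\to i^*F\to G$ in the heart $\scP_\scA(\beta,\beta+1]$. The map $H^k(i^*F)\to H^k(G)$ is bijective for $k<0$ and
injective for $k=0$. On subobjects of $H^0(G)$, the function $e^{-\pi\I\beta}Z_\scA$ has imaginary part at most $m(G)$
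and real part at least $-m(G)$. Therefore the HN factors of $i^*F$ of phase $>\beta+\kappa$ have total mass at most $C_\kappa m(G)$.
The other factors of $i^*F$ and those of $j^*F$ have phases in $(\alpha,\beta+\kappa]$. For small $\eps_0$ we conclude that
\begin{equation}\label{eq:sector}
 \arg Z(F)\in\pi(\alpha-\kappa,\beta+\kappa),\qquad m_\scA(i^*F)+m_\scB(j^*F)\le2|Z(F)|.
\end{equation}

We claim that the number $1/10$ in the definition of a gluing can be improved from $1/5$ to $\kappa$. Let $F\in\scP(\phi)$, and let
$F'\to F\to F''$ be its truncation with $F'\in\scQ(>\phi+\kappa)$. Then $F'\in\scQ(\phi+\kappa,\phi+\frac15]$ lies in
$\scP(>\phi-\frac15)$. It also lies in $\scP(\le\phi)$, being an extension of $F$ by $F''[-1]$.
By \eqref{eq:sector} it is zero. The lower bound is similar.

Hence the existence of a gluing is an open condition. It is closed because \eqref{eq:sector} gives the bound on $\|U\|$, and so on the speed.
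\end{proof}

A \emph{configuration} is a finite family $w=(w_i)$ of distinct complex numbers. It is \emph{generic} if the $\Im w_i$ are distinct. We write
$j\prec_wi$ if $w_i-w_j$ is real and positive. A \emph{mutation system} on $\scC$ assigns admissible embeddings
$\Phi_i^w\colon\scB_i\to\scC$ to each generic point $w$ of the universal cover of the space of configurations. Their images
generate $\scC$, there are no morphisms from the $i$-th to the $j$-th if $\Im w_i>\Im w_j$, and the following holds.
\begin{itemize}
\item[(M)] For generic $w$ and $w'$ close to any given $w^0$, the components with $j\prec_{w^0}i$ generate the same
subcategory, and $\Phi_i^w$ and $\Phi_i^{w'}$ agree modulo it.
\end{itemize}
In other words, a component is mutated through those whose points cross the horizontal ray to its left.
By the braid relations \cite{BK}, a decomposition whose iterated mutations are admissible extends to a unique mutation system.

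\begin{proposition}\label{pr:glue}
Fix a mutation system, a compact set $X$ in the universal cover, and $\sigma_i^0\in\Stab\scB_i$ of finite type.
There is $C$ such that the following holds for small $\eta>0$ and $R\ge R_0(\eta)$.
Let $w\in X$, $\sigma_i=(Z_i,\scP_i)\in\Stab\scB_i$, and a central charge $Z$ on $\scC$ satisfy
\[
 \dist(\sigma_i,e^{Rw_i}\sigma^0_i)\le\eta R,\qquad\|Z\Phi_i^{w'}-Z_i\|_{\sigma_i}\le1/100
\]
for some generic $w'$ within $\eta$ of $w$. Then $Z$ has a canonical lift, continuous in these data.
It is within distance $C\eta R$ of the direct sum of the $e^{Rw_i''}\sigma_i^0$ for a generic $w''$ within $C\eta$ of $w$.
If the $\Im w_i$ differ by at least $C\eta$, it is the direct sum, along $\Phi^w$, of deformations of the $\sigma_i$.
\end{proposition}

\begin{proof}
We first work near one configuration $w^0$, on the product of the balls of radius $\eta_0R$ around the $e^{Rw_i^0}\sigma_i^0$.
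Divide the indices into rows according to $\Im w_i^0$, and let $\Phi^+$ be the decomposition at $w^+=e^{\I\eps}w^0$ for small $\eps>0$.
Within a row, add the components one at a time from left to right. At each step $\scA$ is generated by the earlier components,
$\scB=\scB_i$, and $j_!=\Phi_i^+$.

At the point $(e^{Rw_i^+}\sigma_i^0)_i$ the direct sum exists and is a gluing, and $i^*j_*$ multiplies masses by $O(e^{-cR})$ for some $c>0$.
By induction, the gluing on $\scA$ is a Lipschitz function of the $\sigma_j$ with a universal constant.
So this factor is $O(e^{-cR+C\eta_0R})$ on the whole product of balls, and Lemma \ref{lm:glue} applies if $\eta_0$ is small.
Different rows are separated by phase gaps of order $R$, and we take their direct sum.
This gives a Lipschitz map $\mathrm{gl}$ from the product of balls to $\Stab\scC$.

By (M), the functionals $Z\Phi_i^{w'}$ and $Z\Phi_i^+$ differ by contributions of the components $j\prec_{w^0}i$, which have
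exponentially small $\sigma_i$-norm. We define the lift of $Z$ by applying $\mathrm{gl}$ to the deformations of the $\sigma_i$
with central charges $Z\Phi_i^+$. For generic $w''$ near $w^0$, a direct sum along $\Phi^{w''}$ is a gluing at each step, because the
subcategories $\scA$ are generated by some of its components. So it is the value of $\mathrm{gl}$ at the corresponding point.

This proves the last two assertions. It also shows that the lift is obtained by continuation from a direct sum at a nearby $w''$, and so does
not depend on $w^0$. Finitely many such charts cover $X$.
\end{proof}

The constants in this proof depend on the $\sigma_i^0$ only through two bounds, concerning the finitely many decompositions which occur.
One is the range of degrees in which morphisms between semistable objects of different components vanish. The other is
the factor by which projections from one decomposition to another multiply masses.

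\section{Twisted products}\label{sc:prod}

Fix integers $\ell\ge2$ and $b\ge1$. Let $\scE$ be the bounded derived category of finitely generated graded $\bC[p]$-modules,
with free modules $P_j$ and $p\colon P_j\to P_{j+1}$. Let $\Delta$ be the autoequivalence with $\Delta P_j=P_{j+\ell}[-2\ell b]$, and $\Ebar$ the
orbit category. It is the perfect derived category of a graded cyclic quiver with $\ell$ vertices. For $a\in\bC$, put
\[
 h(v)=v^\ell-av,\qquad Z'_a(P_j)=\ell\int_{\arg v=2\pi j/\ell}e^{-h(v)}v^{\ell b}\frac{dv}v .
\]
The integrand defines a flat surface with a cone point $0$ of angle $2\pi\ell b$ and $\ell$ points of infinite angle. Its
Fukaya category is $\Ebar$, and $P_j$ is the arc from $0$ to the $j$-th of these points. We use the following results of Haiden, Katzarkov and Kontsevich
\cite[Theorem 5.3 and Section 2.4]{HKK}. The family $Z'_a$ has a lift $\sigma'_a$ on $\bC$, whose stable objects are the saddle connections.
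After a general rotation, the heart has finite length. Its $\ell$ simple objects are the saddle connections in the horizontal
strips of finite height, and they form a tree. Morphisms between them are given by the angles at common endpoints, the degree being the
number of horizontal rays in the angle.

A cycle of morphisms of degree one would have to go around $0$, where there are $2\ell b$ horizontal rays but at most $\ell$ arcs.
So there is no such cycle, and the simple objects have lifts $S_1,\dots,S_\ell\in\scE$ with
\begin{equation}\label{eq:forest}
 \Hom^{\le1}(S_i,\Delta^mS_j)=0\qquad(m\ne0).
\end{equation}

For $a\ne0$, the \emph{critical points} of $h$ are $0$ and the zeros of $h'$. The \emph{thimble} of a critical point $\xi$ is the arc
through $\xi$, or from $\xi$ if $\xi=0$, along which $h-h(\xi)\ge0$.

\begin{lemma}\label{lm:thimble}
If the configuration of the numbers $-h(\xi)$ is generic, then the thimbles are $\sigma'_{R^{1-1/\ell}a}$-stable for $R\gg0$. They form a
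semiorthogonal decomposition of $\Ebar$, which satisfies {\rm(M)} as $a$ varies.
\end{lemma}

\begin{proof}
After rescaling $v$, the form is $e^{-Rh}v^{\ell b-1}dv$. Solve $h(v)=h(\xi)+s^2$ on a thin strip $|\Im s|\le\eps$.
The metric becomes a multiple of $|e^{-Rs^2}g(s)\,ds|$, where $g$ is algebraic with no zeros or poles in the strip, except at $s=0$ if $\xi=0$.
For large $R$ its density increases with $|\Im s|$ on $\eps/2\le|\Im s|\le\eps$. Hence a shortest path joining the two ends of the thimble
stays inside the strip, and is a saddle connection.

The phases are $-R\Im h(\xi)/\pi+O(1)$, which forces semiorthogonality. The periods have distinct asymptotics, so the $\ell$ arcs
form a spanning tree, and they generate $\Ebar$ because concatenation of arcs is given by cones. When $a$ varies, a thimble
changes by concatenation with the thimbles whose critical values cross its ray. This is (M).
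\end{proof}

Let $\scD$ be a category with an autoequivalence $L$. Let $\boxtimes\colon\scD\times\scE\to\scF$ be a bi-exact functor whose image generates $\scF$, such that
$LE\boxtimes\Delta F\cong E\boxtimes F$, $K(\scF)=\bigoplus_{j=0}^{\ell-1}K(\scD)\boxtimes P_j$, and
\[
 \Hom^*(E\boxtimes F,E'\boxtimes F')=\bigoplus_m\Hom^*(E,L^mE')\otimes\Hom^*(F,\Delta^mF').
\]
A quadratic inequality was used in a similar way by Liu \cite{Liu} for products with curves.

\begin{proposition}\label{pr:prod}
Fix $A>0$. Let $\sigma=(Z,\scP)\in\Stab\scD$ and a continuous family of central charges $Z_a$ on $\scF$, $|a|\le A$, satisfy
\[
 \dist(\sigma,L\sigma)\le\eta,\qquad\|Z_a(-\boxtimes P_j)-Z'_a(P_j)Z\|_\sigma\le\eta\quad(0\le j<\ell).
\]
If $\eta$ is small in terms of $A$, then $Z_a$ has a canonical lift $\Sigma_a$, continuous in the data, and
$\|U\|_{\Sigma_a}\le C_A\max_j\|U(-\boxtimes P_j)\|_\sigma$. If $E\in\scP(\phi)$, and $F$ belongs to a fixed finite set and is
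$\sigma'_a$-stable of phase $\phi'$, then the phases of $E\boxtimes F$ tend uniformly to $\phi+\phi'$ as $\eta\to0$.
\end{proposition}

\begin{proof}
Locally in $a$, rotate $\sigma'_a$ so that its phases lie in $\bZ+[-\eps,\eps]$ with $\eps<1/2$. Let $S_i$ be the simple objects of the heart as in
\eqref{eq:forest}, and $\scA$ their extension closure. Define $U$ and $V$ on $E\boxtimes S_i$ as $Z(E)\Re Z'_a(S_i)$ and $Z(E)\Im Z'_a(S_i)$.

\emph{Step 1.} The extension closures $\scP_0(\phi)$ of the objects in $\scP(\phi)\boxtimes S_i$ define a stability condition $\Sigma^0$ with central charge $U$.
Indeed, the degrees in $\Hom^*(S_i,\Delta^mS_j)$ grow linearly in $|m|$, while $L^m$ moves phases by at most $|m|\eta$. So \eqref{eq:forest} shows that
only $m=0$ contributes to $\Hom^{\le1}(E\boxtimes S_i,E'\boxtimes S_j)$ when $\phi(E)\ge\phi(E')$. This gives the required vanishing of morphisms.

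Every object has a filtration with factors $E\boxtimes S_i$, $E$ semistable. Two adjacent factors in the wrong order either split and can be exchanged,
or form an object $E''\boxtimes S_i$, which we refilter by the HN filtration of $E''$. Neither move increases the total mass or the range of phases, so only finitely many sequences of
classes occur. Each move decreases the mass or increases the sequence of phases lexicographically, so we arrive at an HN filtration.
The support property is inherited from $\sigma$.

\emph{Step 2.} On $\Sigma^0$-semistable objects, $V/U$ is real and at most $\tan\pi\eps$ in absolute value. By Lemma \ref{lm:disc}, the family $Z^s=U+\I sV$ has a
lift $\Sigma^s$ near $s=0$ and on $\Re s>0$. The path $0\le s\le1$ has bounded length. Moreover, for $s>0$ and $\Sigma^s$-semistable $G$, the number
$y(G)=\I V(G)/Z^s(G)$ lies in the closed disc with diameter $[0,1/s]$.

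\emph{Step 3.} Let $E$ be stable and $F\in\scA$ semistable. We claim that $E\boxtimes F$ is $\Sigma^s$-semistable for all $s\ge0$.
The functor $E\boxtimes-$ from $\scA$ to $\scP_0(\phi)$ is exact and fully faithful, and preserves simple objects. So the subobjects of $E\boxtimes F$ come from $F$, which
gives the claim for small $s$. Semistability is a closed condition. At any $s>0$ where it holds, $y(E\boxtimes F)$ is on the boundary of the disc, and is a convex combination
of the values of $y$ on the stable factors. These values are therefore all equal, so the factors keep a common phase near $s$. This proves the claim.

\emph{Step 4.} The central charge $Z_a$ is within $O(\eta)$ of $Z^1$ in the norm of $\Sigma^1$, and we let $\Sigma_a$ be the corresponding deformation. The stated properties follow from Steps 2 and 3.
The last of them shows that $\Sigma_a$ has $\dd\le\eps'+o(1)$ from the aligned stability condition $\Sigma^0$ of any other choice of heart, whose phases lie in $[-\eps',\eps']$ with $\eps'<1/2$. Two choices thus give
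lifts with $\dd<1$, which coincide.
\end{proof}

\section{Laplace transform of stability conditions}\label{sc:laplace}

Put $\psi=Q\,(e^\tau/\prod q_\nu^{q_\nu})^{1/Q}$. If $N=0$, then $F=e^{-\psi}/Q$. If $N>0$, then Mellin inversion gives
\begin{equation}\label{eq:borel}
 F(\tau)=\int_1^\infty e^{-\psi u}\varphi(u)\,du .
\end{equation}
Here $\varphi$ solves a hypergeometric equation in $u^Q$, so it has moderate growth and is singular only at $u^Q=0,1,\infty$, and $\varphi\sim c(u-1)^{N/2-1}$ at $u=1$.
Rotating the ray, we get the classical expansion $F\sim c'\psi^{-N/2}e^{-\psi}$ for $|\arg\psi|<\pi+\pi/Q$.

Consider the configuration of the $Q$ points $-e^{\I\alpha_j}$, where $\alpha_j=(\Im\tau-2\pi j)/Q\in[-\pi,\pi)$. Shrink all the angles $\alpha_j$ by a common factor until they are small, and attach $\scO_\bP(j)$ to the $j$-th point.
This full exceptional collection defines a mutation system, which we call the \emph{Beilinson system}. The helix relation between $\scO_\bP(j)$ and $\scO_\bP(j+Q)$ shows that the definitions
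for different $\Im\tau$ agree, and that $\tau\mapsto\tau+2\pi\I$ acts by $\otimes\scO_\bP(1)$. Its $j$-th object differs from $\scO_\bP(j)$ by objects whose points lie strictly further left,
so it has the same asymptotics. Proposition \ref{pr:glue} with $R=|\psi|$ thus lifts $Z^\bP_\tau$ for $\Re\tau\gg0$. Theorem \ref{th:P} follows from the statement
\begin{itemize}
\item[(H)] this lift extends to a family $\sigma^\bP_\tau$ on $\bC$.
\end{itemize}
It is obvious for $N=0$, and is proved in general in Section \ref{sc:P}. \emph{We assume {\rm(H)} in this section.}

\begin{lemma}\label{lm:slow}
The speed of $\sigma^\bP_\tau$ is $O(|\psi|)$ as $\Re\tau\to\infty$ and $O(1/|\Re\tau|)$ as $\Re\tau\to-\infty$. Consequently
\begin{equation}\label{eq:slow}
 \dist(\sigma^\bP_\tau,\sigma^\bP_{\tau'})\le\eps(\tau)|\tau'-\tau|+C|\psi(\tau')|,
\end{equation}
where $\eps(\tau)\to0$ as $\Re\tau\to-\infty$.
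\end{lemma}

\begin{proof}
Proposition \ref{pr:schwarz}(b) and the equation $\prod_{\nu,a}(a-q_\nu\partial_\tau)F=e^\tau F$ bound the speed by $C(1+|\psi|)$.
So $\otimes\scO_\bP(1)$ moves phases by a bounded amount for $\Re\tau\le0$. Every coherent sheaf $G$ is an iterated extension of objects $\scO_\bP(j)[i]$
with $0\le j<Q$ and $|i|\le C$, so the derived tensor product with $G$ also moves phases by a bounded amount, independent of $G$.

Let $\scO_x$ be the structure sheaf of a closed point of $\bP$. If $E\in\scP(\phi)$ has non-zero derived fiber at $x$ in degree $-i$, then a twist of $\scO_x[i]$ is a summand of $E\otimes\scO_x$. Hence
$\scO_x$ has phases within $C$ of $\phi-i$. Taking for $E$ an HN factor of $\scO_\bP$ with full support, we see that all the $\scO_x$ have phases within $C'$ of one number $\phi_0(\tau)$.
The same remark then bounds the Tor-amplitude of semistable objects. So the slicing is within a bounded distance of the standard $t$-structure shifted by $\phi_0(\tau)$.

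Let $G$ be the sum of the twists of one $\scO_x$. The functions $\phi^\pm(G)$ are periodic in $\tau$, and their averages over $\Im\tau$ are convex and concave respectively, with bounded difference.
Hence $\phi_0=c\Re\tau+O(1)$. By Proposition \ref{pr:schwarz}(a), the family $e^{-\pi\I c\tau}\sigma_\tau^\bP$ has speed $O(1/|\Re\tau|)$. The mass of $G$ in this family changes by the factor $e^{2\pi^2c}$
over one period, so $c=0$.
\end{proof}

For positive integers $\bb=(b_1,\dots,b_r)$, let $\scX$ be the category of perfect dg modules over the sheaf of algebras $\Sym\big(\bigoplus_k\scO_\bP(d_k)[-2b_k]\big)$.
These are complexes on the total space $\pi\colon V\to\bP$ of $\bigoplus_k\scO_\bP(-d_k)$, with fiber coordinates $p_k$ of degree $2b_k$. Any $r\ge1$ is allowed here. Put $\tau=\log t-\pi\I Q$ and
\begin{equation}\label{eq:laplace}
 Z_\tau(\pi^*E)=\int_{p>0}e^{-\sum p_k}\,Z^\bP_{\tau+\sum d_k\log p_k}(E)\prod_kp_k^{b_k}\frac{dp_k}{p_k}.
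\end{equation}
This converges for $|t|<\lambda$. For $\bb=\bone$ it is the series \eqref{eq:Z}, with $[\iota_*E]$ replaced by $[E]$.

Suppose that a stability condition on $\bP$ satisfies $\Hom^{\le1}(\scP(\phi),\scP(\phi')\otimes\Sym^{>0})=0$ for $\phi'\le\phi$.
As in Step 1 above, $\pi^*\scP$ then defines a stability condition on $\scX$, which we call \emph{induced}.

\begin{proposition}\label{pr:laplace}
The central charge \eqref{eq:laplace} lifts to a family $\Mt\to\Stab\scX$. For $\Re\tau\ll0$, it is induced from a deformation of a multiple of $\sigma^\bP_\tau$, its speed tends to $0$, and
$\tau\mapsto\tau+2\pi\I$ acts by $\otimes\scO(1)$.
\end{proposition}

The proof occupies the remainder of this section. Put $\ell=2Q$ and $\zeta=e^{2\pi\I/\ell}$. Let $\scC$ be the category of objects of $\scX$ equivariant under the group $\mu_\ell^r$ acting on the $p_k$. For $\bj\in\bZ^r$ we put
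\[
 E\boxtimes P_{\bj}=\pi^*E(-\bd\cdot\bj)\otimes\chi^{\bj}[2\bb\cdot\bj],
\]
with the characters $\chi^{\bj}$ normalized so that $p_k$ maps this object to $E\boxtimes P_{\bj+e_k}$. Thus $\scC$ is obtained from $D^b\coh\bP$ by $r$ twisted products as in Section \ref{sc:prod}, with $L=\otimes\scO(\ell d_k)$.
For $a\in\bC^r$, set $h=\sum_k(v_k^\ell-a_kv_k)$ and
\begin{equation}\label{eq:Za}
 Z_{t,a}(E\boxtimes P_{\bj})=\ell^r\int_{\arg v_k=2\pi j_k/\ell}e^{-h(v)}\,Z^\bP_{\tau+\ell\sum d_k\log v_k}(E)\prod_kv_k^{\ell b_k}\frac{dv_k}{v_k}.
\end{equation}
Rotating the $v_k$ gives
\begin{equation}\label{eq:sym}
 Z_{t,\zeta^{-\bj}a}(G\otimes\chi^{\bj})=Z_{t,a}(G).
\end{equation}
For $x=(t,a)$ we write $xR=(t,R^{1-1/\ell}a)$. After the substitution $v\mapsto R^{1/\ell}v$, the integrand for $xR$ involves $e^{-Rh}$ and $Z^\bP$ at the point where $\psi$ is replaced by $R\psi v^{2\bd}$.

\subsection*{The region near $t=0$}
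By \eqref{eq:slow} and dominated convergence, the functional \eqref{eq:Za} differs from $\prod_kZ'_{a_k}(P_{j_k})\,Z^\bP_\tau$ by $o(1)$ in the norm of $\sigma^\bP_\tau$, as $\Re\tau\to-\infty$ with $a$ bounded.
The same holds for its derivative in $\tau$. We apply Proposition \ref{pr:prod} $r$ times. The bound on norms shows at each step that the speed in $\tau$ tends to $0$, and naturality shows that $\tau\mapsto\tau+2\pi\I$ acts by
$\otimes\scO(1)$. So the hypotheses of the next step hold. We obtain:

\begin{lemma}\label{lm:start}
For every $A$, the family $Z_{t,a}$ lifts on $\{|a|\le A,\ \Re\tau\le-T(A)\}$.
\end{lemma}

\subsection*{Large $a$ and small $t$}
Fix a general $a$. The critical points $\xi$ of $h$ are the tuples of critical points of its summands. We call $\xi$ a \emph{boundary} point if some coordinate vanishes, and an \emph{interior} point otherwise.
Let $S_\xi$ be the product of the thimbles, and $\scB_\xi$ the subcategory generated by the objects $E\boxtimes S_\xi$.

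For interior $\xi$ we have $\scB_\xi\cong D^b\coh\bP$. In general, $\bigoplus_{j=0}^{Q-1}\scO(j)\boxtimes S_\xi$ generates $\scB_\xi$. Its graded endomorphism ring is that of a tilting bundle on the total space of
$\bigoplus_{\xi_k=0}\scO_\bP(-\ell d_k)$, and so is Noetherian of finite global dimension. The morphisms between this generator and any object form a finitely generated module, since $V$ is proper over its affinization. Resolving this module shows that $\scB_\xi$ is admissible, and the
same argument applies to its mutations. By Lemma \ref{lm:thimble}, as $x$ is replaced by $xe^{\I\vartheta}$, these subcategories follow a mutation system for the configuration $-e^{\I\vartheta}h(\xi)$. We call it the \emph{coarse} system.

For $\Re\tau\ll0$, the family $\sigma^\bP_\tau$ induces stability conditions of finite type on $\scB_\xi$, which we denote by the same symbol.
The projections between coarse decompositions send $E\boxtimes S_\xi$ to extensions of a bounded number of objects $E(j)\boxtimes S_{\xi'}[i]$, with $i$ and $j$ bounded.
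So Proposition \ref{pr:glue} holds uniformly in such $\tau$, with $\sigma_\xi^0=\sigma^\bP_\tau$.

Let $Z_\xi$ be the functional on $K(\bP)$ given by the integral for $xR$ over a small neighborhood of $\xi$ in the thimble. Put
\[
 \tau_\xi=\tau+Q\log R+\ell\sum_{\xi_k\ne0}d_k\log\xi_k-\ell\sum_{\xi_k=0}d_k\log(-Ra_k).
\]

\begin{lemma}\label{lm:local}
Let $c_\xi R^{\alpha_\xi}e^{-Rh(\xi)}$ be the leading term of the same integral without the factor $Z^\bP$, and let $\overline Z_\xi$ be the quotient of $Z_\xi$ by this term. The following hold as $|R|\to\infty$.
\begin{enumerate}
\item If $\xi$ is a boundary point and $\Re\tau$ is bounded above, then $\Re\tau_\xi\to-\infty$, and
$\overline Z_\xi-Z^\bP_{\tau_\xi}$ tends to $0$ in the norm of $\sigma^\bP_{\tau_\xi}$.
\item The same convergence holds for interior $\xi$ as long as $|R\psi|$ is bounded.
\item If $\xi$ is interior, $|\psi|$ is small and $|R\psi|$ is large, then
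$\overline Z_\xi(E)=Z^\bP_{\tau_\xi}(E)\exp(O(|R\psi^2|)+o(1))$ for the objects $E$ of the Beilinson system near $\Im\tau_\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\|Z^\bP_{\tau'}-Z^\bP_\tau\|_{\sigma^\bP_\tau}\le\exp\dist(\sigma^\bP_\tau,\sigma^\bP_{\tau'})-1$. In (1), $\Re\tau_\xi\to-\infty$ because $\ell>Q$.
Rescale the coordinates with $\xi_k=0$ by $R$, and the others, centered at $\xi_k$, by $R^{1/2}$. The term $C|R\psi v^{2\bd}|$ in \eqref{eq:slow} vanishes to second order at $\xi$ in the former coordinates, so
it is at most half of $\Re R(h-h(\xi))$ near $\xi$. Dominated convergence gives (1), and also (2).
In (3), the function $\log Z^\bP(E)$ has derivatives $O(|R\psi|)$ on a fixed complex neighborhood of $\xi$. It is thus a small holomorphic perturbation of the phase $-Rh$, and the saddle point method applies.
\end{proof}

Let $|t|\le t_0$ with $t_0$ small. Then $Z_\xi$ has a lift $\sigma_\xi$ on $\scB_\xi$. In cases (1) and (2) it is a deformation of a multiple of $\sigma^\bP_{\tau_\xi}$.
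In case (3) it is given by Proposition \ref{pr:glue} for the Beilinson system, with large parameter $|R\psi|$ and $\eta=O(|\psi|)+o(1)$. The two lifts agree where both apply.
We have
\[
 \dist(\sigma_\xi,e^{-Rh(\xi)}\sigma^\bP_\tau)=O(\log|R|)+O(|R\psi|),
\]
and the rest of the thimble contributes an exponentially small error. So Proposition \ref{pr:glue} for the coarse system lifts $Z_{xRe^{\I\vartheta}}$ for all $|t|\le t_0$ and all large $R$, with $\tau$ on a horizontal ray and $\vartheta$ in any compact interval.

For fixed $R$, generic $\vartheta$ and $\Re\tau\to-\infty$, the lift of Lemma \ref{lm:start} assigns to $E\boxtimes S_\xi$ phases close to $\phi(E)+\phi(S_\xi)$, by Proposition \ref{pr:prod} and Lemma \ref{lm:thimble}.
The present lift does the same for a suitable choice of the $\log c_\xi$. Hence the two lifts coincide.

\subsection*{Large $a$ and arbitrary $t$}
The \emph{fine} critical points are the boundary points of $h$, together with the critical points in $(\bC^\times)^r$ of the $Q$ polynomials
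\[
 f_\omega=h+\omega\psi v^{2\bd},\qquad\omega^Q=1 .
\]
Let $w_i$ be the negatives of their critical values. Let $\scU\subset\Mt\times(\bC^\times)^r$ be the set where the critical points are non-degenerate and the $w_i$ are distinct. It is the complement of a hypersurface, and meets every fiber over $\Mt$.
Indeed, non-degeneracy for general $a$ is Sard's theorem, and the gradient in $a$ of a critical value is minus the critical point.

For $|t|=t_0$ the fine points coming from an interior $\xi$ form a small cluster, with $w\approx-h(\xi)-\omega\psi\xi^{2\bd}$. Refining $\scB_\xi$ by the Beilinson system gives a mutation system for the $w_i$, which we call the \emph{fine} system.
Its components $\scB_i$ are the boundary categories $\scB_\xi$ and categories generated by an exceptional object.
As $\vartheta$ varies, it remains this two-step refinement outside a set of small measure, since the braid of the $w_i$ is a cable of the coarse braid.

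Each fine point has a formal expansion $\widehat Z_i$, a functional on $K(\scB_i)$ whose values are $e^{Rw_i}$ times series in rational powers of $R$ and $\log R$. For a boundary point it is the expansion of $Z_\xi$.
For a critical point $\xi$ of $f_\omega$ it is the stationary phase series, with leading coefficient a constant multiple of
\begin{equation}\label{eq:prefactor}
 (\psi\xi^{2\bd})^{-N/2}\,\prod_k\xi_k^{\ell b_k-1}\,\big(\det f''_\omega(\xi)\big)^{-1/2}.
\end{equation}
We continue the $\widehat Z_i$ along paths in $\scU$.

\begin{lemma}\label{lm:stokes}
The family $Z_{t,a}$ continues analytically to $\Mt\times\bC^r$. If $x\in\scU$ has a generic configuration, there is a unique isomorphism
$(\gamma_i^x)\colon\bigoplus_iK(\scB_i)_\bC\to K(\scC)_\bC$ such that $Z_{x'R}\,\gamma_i^x\sim\widehat Z_i$, uniformly for $x'$ near $x$ and $|\arg R|\le\pi/2$.
These maps satisfy the analogue of {\rm(M)}.
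\end{lemma}

\begin{proof}
Insert into the rescaled integral a polynomial in $v$ and $y=R^{-1}\partial_\tau$, where $\partial_\tau$ acts on $Z^\bP$. Integration by parts and the equation for $F$ give relations which reduce at $R=\infty$ to
\[
 v_k\partial_kh=\ell d_ky,\qquad\prod_\nu(-q_\nu y)^{q_\nu}=e^\tau v^{\ell\bd}.
\]
Give $y$ degree $\ell$. The leading forms are a regular sequence exactly when $t\ne\lambda$, and the quotient then has dimension $Q\ell^r$. At $a=0$ and small $t$, the integrals separate the classes in $K(\scC)_\bC$, which has the same dimension.
So they are the solutions of an integrable system of rank $Q\ell^r$, holomorphic on $\Mt\times\bC^r$.

The $R$-equation has a pole of Poincar\'e rank one at infinity. Its leading matrix is multiplication by $Qy-h$ on the quotient, whose eigenvalues are the $w_i$. The $\widehat Z_i$ give a full set of formal solutions.
Hence the formal connection is a direct sum of regular singular connections twisted by $e^{Rw_i}$. The Hukuhara-Sibuya theorem with parameters \cite[Chapter II]{Sa} lifts this decomposition uniquely to a sector of opening greater than $\pi$ centered on a generic direction.

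For the last assertion, expand $\gamma_i^x$ in the decomposition at $x^0e^{\I\eps}$, for $x$ near $x^0$. A term $j\ne i$ can occur only if $e^{Rw_j}$ does not dominate $e^{Rw_i}$ anywhere in $|\arg R|<\pi/2-\eps$, that is, only if $j\prec_{x^0}i$.
\end{proof}

\begin{lemma}\label{lm:match}
Along every path in $\scU$, the fine system satisfies $[\Phi_i^x]=\gamma_i^x$ at all generic points.
\end{lemma}

\begin{proof}
Start at $|t|=t_0$, and fix $\vartheta_0$ away from the exceptional set of small measure and from its translates by multiples of $\pi$. At each $\vartheta$ outside that set, Lemma \ref{lm:local} and the saddle point method give $Z\Phi_i\sim\widehat Z_i$.
By (M), the component at $\vartheta_0$ differs from the one at $\vartheta$ by subdominant terms if $|\vartheta-\vartheta_0|<\pi/2$. For each $j\ne i$, some such $\vartheta$ makes $e^{Rw_j}$ dominate $e^{Rw_i}$.
Hence $[\Phi_i]=\gamma_i$ at $\vartheta_0$, and likewise at $\vartheta_0+\pi\bZ$.

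Now suppose that the equality holds at generic points $x$ and $xe^{\pi\I}$, and let $0<\vartheta<\pi$ be generic. For both $[\Phi]$ and $\gamma$, the transition matrix from $x$ to $xe^{\pi\I}$ is a product of two block unipotent matrices.
They are supported on the pairs which cross before and after $\vartheta$ respectively. Such matrices form two subgroups with trivial intersection, so the factors agree, and the equality holds at $xe^{\I\vartheta}$.
Since both sides are locally constant at generic points, the set of $x$ on the path for which the equality holds along the whole line $xe^{\I\vartheta}$ is open and closed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:laplace}]
Take a path $x_s=(t_s,a_s)$ which starts at $\Re\tau\ll0$, follows the horizontal ray to $|t|=t_0$, and then stays in $\scU$. Every path in $\Mt$ starting on this ray is covered by such a path.
On the last part, Lemmas \ref{lm:stokes}, \ref{lm:match} and \ref{lm:local}(1) verify the hypotheses of Proposition \ref{pr:glue} for the fine system, with the $\sigma_i$ at distance $O(\log R)$ from $e^{Rw_i}\sigma_i^0$.
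So $Z_{x_sRe^{\I\vartheta}}$ lifts for large $R$. At $|t|=t_0$ and $\vartheta=\vartheta_0$ this lift and the coarse one are the same direct sum.

We have now lifted the boundaries of the discs $\{(t_s,za_s)\mid|z|\le R^{1-1/\ell}\}$, and by Lemma \ref{lm:start} the whole of the first disc. Corollary \ref{cr:hartogs} lifts all the discs.
Their centers give a lift of every path in $\Mt$, and hence a lift $\sigma_{t,0}$ on $\Mt$. We write $\sigma_{t,a}$ for its continuation along the segment to $(t,a)\in\scU$.

For $a=0$ and $\Re\tau\ll0$, the objects $\pi^*E\otimes\chi^{\bj}$ have phases close to those of $E$, and their central charges do not depend on $\bj$.
So $\sigma_{t,0}$ is induced from $\bP$ there, and it is invariant under all $\otimes\chi^{\bj}$, for every $t$.

Let $\Ind\colon\scX\to\scC$ be the two-sided adjoint of the forgetful functor, and declare $E$ semistable if $\Ind E$ is (cf.\ \cite{MMS}). The forgetful functor preserves semistability, since its composite with $\Ind$ is $\bigoplus_{\bj}\otimes\chi^{\bj}$.
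Every $E$ is a direct summand of the object underlying $\Ind E$, and so has an HN filtration. After division of the central charge by $\ell^r$, this is the required family.
\end{proof}

\section{Weighted projective spaces}\label{sc:P}

Here we prove (H) for $N>0$, and with it Theorem \ref{th:P}. The idea is to apply Proposition \ref{pr:laplace} over the base $\bP(Q)$, where (H) is obvious, and to let the degree of a fiber coordinate tend to infinity.

Let $b=Qb'$ be large, and let $\scX_b$ be the category of Section \ref{sc:laplace} for the base $\bP$, with one fiber coordinate of weight $Q$ and degree $2b$. Its central charge is $Z(\scO(j))=F_b(\tau-2\pi\I j)$, where
\[
 F_b(\tau)=\frac1{2\pi\I}\int\prod_\nu\Gamma(q_\nu s)\,\Gamma(b-Qs)\,e^{-s\tau}ds .
\]
Let $\scX'$ be the category for the base $\bP(Q)$, with fiber coordinates of weights $q_\nu$ and degrees $2b'q_\nu$. Sending $\scO(j)[-2b'j]$ to $\scO(-j)$ for $Q$ consecutive values of $j$ gives an equivalence
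$\scX_b\cong\scX'$, since both sides are the perfect derived category of the graded algebra $\bC[x_0,\dots,x_N]\rtimes\mu_Q$. The substitution $s\mapsto b'-s$ identifies the central charge on $\scX_b$ with $e^{-b'\tau}$ times the one on $\scX'$ at $-\tau$.
Proposition \ref{pr:laplace} therefore lifts it. For $\Re\tau\gg0$, these $Q$ objects $\scO(j)$ are stable, with phases $2b'j+\text{const}+o(1)$.

Fix $\Im\tau$ so that the $|\alpha_j|$ are distinct and less than $\pi$, use these $Q$ values of $j$, and put $s=|\psi|$. By \eqref{eq:borel},
\[
 F_b=\Gamma(b)\int_1^\infty(1+\psi u)^{-b}\varphi(u)\,du .
\]
Rotate the ray to the direction $\frac12\arg(1+1/\psi)$, along which both $|u|$ and $|1+\psi u|$ increase. Watson's lemma gives
\[
 F_b(\tau-2\pi\I j)=\Gamma(b)(1+s)^{-b}\exp(Rw_j+O(\log R))
\]
uniformly for large $R$, where
\[
 R=\frac{bs}{1+s},\qquad w_j=-\frac{1+s}s\log\frac{1+se^{\I\alpha_j}}{1+s}.
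\]
The configuration $w$ moves from $(-\I\alpha_j)$ at $s=\infty$ to $(1-e^{\I\alpha_j})$ at $s=0$, and its real parts are always ordered by $|\alpha_j|$.
Attach the line bundles $\scO_\bP(j)$ at $s=\infty$. Each of them is modified only by objects whose points lie further left, and we arrive at the Beilinson system.
So Proposition \ref{pr:glue} lifts the central charge on $D^b\coh\bP$ from $s=\infty$ down to $R=R_0$, where $R_0$ is independent of $b$.

Since $|R\Im w_j|\le b|\alpha_j|$, the distance estimate in that proposition gives $\eps>0$ such that
\[
 \Hom^k\big(\scP(\phi),\scP(\phi')(mQ)\big)=0\qquad\text{if }m\ge1\text{ and }k+\phi'-\phi<-2b(1-\eps).
\]
Hence these stability conditions induce stability conditions on $\scX_b$. They agree with the family obtained from $\scX'$ for large $s$, and so along the whole ray.

Now put $\tau'=\tau+Q\log b$. Then $F_b/\Gamma(b)\to F(\tau')$ locally uniformly as $b\to\infty$, and the endpoint $R=R_0$ of the above lift converges to a point of the lift in (H).
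Fix a large disc in the $\tau'$-plane containing this point. For large $b$ it lies in the region $|t|<\lambda$ for $\scX_b$, and the coefficients of the equation
\[
 \prod_{\nu,a}(a-q_\nu\partial_\tau)F_b=e^{\tau'}b^{-Q}\prod_{j=0}^{Q-1}(b+j+Q\partial_\tau)F_b
\]
converge. By Proposition \ref{pr:schwarz}(b), the speed of the family on $\scX_b$ is bounded on the disc, independently of $b$.

As long as this family is induced, the family on $\bP$ has the same speed, and so stays within a bounded distance of a fixed stability condition. For large $b$ the vanishing needed for induction then persists.
Hence the family is induced on the whole disc, and we obtain lifts of $F_b/\Gamma(b)$ on $D^b\coh\bP$ with uniformly bounded norms. Their deformations lift $Z^\bP$ on the disc. This proves (H).

\section{Monodromy at the conifold point}\label{sc:conifold}

From now on $\bb=\bone$ and $n=N-r\ge1$. Let $K\in\scX$ be the sheaf $\scO_\bP(-Q)$ on the zero section, and write $K_{\bj}=K\otimes\chi^{\bj}\in\scC$.
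The Koszul resolution shows that $\Hom^*(K_{\bj},K_{\bj'})$ is $\bC$ for $\bj'=\bj$, is $\bC[-n]$ for $\bj'=\bj-\bone$, and vanishes otherwise, the indices being taken modulo $\ell$.
So $K$ is $n$-spherical in $\scX$. Its twist $T$ \cite{ST} lifts to the autoequivalence
\[
 T(E)=\Cone\Big(\bigoplus_{\bj\in(\bZ/\ell)^r}\Hom^*(K_{\bj},E)\otimes K_{\bj}\to E\Big)
\]
of $\scC$, which commutes with $\Ind$ and satisfies $T(K_{\bj})=K_{\bj+\bone}[1-n]$.

\begin{proposition}\label{pr:twist}
The family on $\scX$ satisfies $\sigma_{g_\lambda t}=T\sigma_t$.
\end{proposition}

We compare the two sides on $\scC$ at $xR$ with $R\gg0$, where they are direct sums along the fine system.
Put $\epsilon=\lambda-t$. At $\epsilon=0$, the non-zero solutions of $v_k\partial_kf_\omega=0$ for $a=0$ form $\ell^{r-1}$ lines, spanned by the vectors $\zeta^{\bj}\nu$ with $j_1=0$ and $\nu_k=d_k^{1/\ell}$.
They are transversally non-degenerate. Write $v=su$ with $u_1=1$, and apply the implicit function theorem to the critical equations in $u$ and $s^{1-\ell}$. As $\epsilon\to0$, we find that $\ell-1$ critical points go to infinity along each line, with
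\begin{equation}\label{eq:outer}
 s^{\ell-1}\sim c\,\frac{a\cdot\zeta^{\bj}\nu}{\epsilon},\qquad
 w=c'\,(a\cdot\zeta^{\bj}\nu)^{\ell/(\ell-1)}\epsilon^{-1/(\ell-1)}(1+O(\epsilon)).
\end{equation}
For these \emph{outer} points, \eqref{eq:prefactor} is asymptotic to a constant times $\epsilon^{-1/2}s^{-\ell n/2}$. For general $a$, the remaining \emph{inner} points, their values and their expansions are holomorphic at $\epsilon=0$.

Take $|a_2|,\dots,|a_r|\ll|a_1|$ and $\epsilon$ very small. The outer values then form $\ell-1$ small clusters, evenly spaced on a large circle. Start from $t\in(0,\lambda)$ and a general $a$ close to a positive vector, and pass to $xe^{-\pi\I}$.
Number the clusters counterclockwise by $j\in\bZ$, as lifts to the universal cover of the circle, so that cluster $0$ is on the negative real axis. Let $\scG_j$ be the set of exceptional objects of cluster $j$, up to shift, when it is rotated to that position.

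\begin{lemma}\label{lm:cluster}
One has $\scG_j=\{K_{\bj}\mid j_1\equiv j\}$.
\end{lemma}

\begin{proof}
Let $a$ be positive and $0<t<\lambda$. For the branch with $\omega\psi<0$, the function $f_\omega$ is proper on the positive orthant, and attains its minimum at an interior point $\xi$. This point satisfies
\[
 \ell\xi_k^\ell=a_k\xi_k+2d_k|\psi|\xi^{2\bd}.
\]
Its logarithmic Hessian is strictly diagonally dominant, so it is non-degenerate. Let $\xi'$ be any other fine point, and $\rho=\max_k|\xi'_k|/\xi_k$. If $\rho>1$, then the equation for $\xi'$ at an index attaining the maximum gives
$\ell\rho^\ell\xi_k^\ell\le\rho a_k\xi_k+2d_k\rho^\ell|\psi|\xi^{2\bd}$, which is false. Since $w=(1-1/\ell)\,a\cdot\xi$, the value of $\xi$ is therefore strictly the rightmost.
At $xe^{-\pi\I}$ it is strictly the leftmost, and its object is not mutated as $t$ increases towards $\lambda$.

For small $t$, the corresponding thimbles are the cones of $p_k\colon P_{-1}\to P_0$, and $\Im\tau_\xi=-2\pi Q$, so the Beilinson object is $\scO_\bP(-Q)$. Hence $K_{\boldsymbol0}\in\scG_0$.

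Now move $a_2,\dots,a_r$ while keeping them small. Cluster $0$ stays leftmost, so its objects are mutated only among themselves. By \eqref{eq:sym} we have $\sigma_{t,\zeta^{-\bj}a}=\sigma_{t,a}\otimes\chi^{\bj}$.
It follows that every $K_{\bj}$ with $j_1=0$ lies in the subcategory generated by $\scG_0$.

Rotating $a_2,\dots,a_r$ once around the origin performs a full twist on the cluster, which acts on its objects by the Serre functor of this subcategory or its inverse \cite{BK}. But $\sigma_{t,a}$ returns to itself, so the objects are unchanged up to shift.
By Serre duality they are mutually orthogonal. They are therefore the only exceptional objects in the subcategory, and are the $\ell^{r-1}$ objects $K_{\bj}$. Finally, replacing $a$ by $\zeta^{-1}a$ brings cluster $j+1$ to the position of cluster $j$, so $\scG_{j+1}=\scG_j\otimes\chi^{\bone}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:twist}]
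Rotate slightly, so that cluster $0$ is just below the negative real axis. The mutation system is defined for all configurations. So we may slide the clusters along the circle into the upper left quadrant, without crossing the negative real axis.
This does not affect the inner components $\scB_i$, and the clusters now carry $\scG_{-1},\dots,\scG_{1-\ell}$. Hence there are no morphisms from these objects to the $\scB_i$. By Lemma \ref{lm:cluster}, $T$ acts on the $\scB_i$ as the left mutation through $\scG_0$.

When $\epsilon$ goes counterclockwise around $0$, the inner points return without braiding. By \eqref{eq:outer} the clusters turn clockwise by one step, and only cluster $0$ crosses the negative real axis. After the same sliding,
the inner components are $T\scB_i$, and the clusters carry $\scG_0,\dots,\scG_{2-\ell}$. These are the images under $T$ of the old objects, up to shifts.

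The inner expansions and their lifts $\sigma_i$ are single-valued around $\epsilon=0$. To compare the outer phases, take a cluster on the negative real axis, with an object $G$ at $(t,a)$, and follow the path
\[
 \big(\epsilon e^{\I\vartheta},\ \zeta^{-1}e^{\I\vartheta/\ell}a\big),\qquad0\le\vartheta\le2\pi,
\]
from $(t,\zeta^{-1}a)$ to $(g_\lambda t,a)$. At the start the object is $G\otimes\chi^{\bone}$, with the phase of $G$. The outer values stay fixed to first order, so the object is not mutated.
Since $s$ is multiplied by $e^{-\I\vartheta/\ell}$, the argument of \eqref{eq:prefactor} increases by $\pi(n-1)$. So $G\otimes\chi^{\bone}[1-n]=T(G)$ has at $(g_\lambda t,a)$ the expansion and the phase which $G$ has at $(t,a)$.

Thus $\sigma_{g_\lambda t,a}$ and $T\sigma_{t,a}$ become, after scaling by $R\gg0$, direct sums over the same components with the same expansions and asymptotically equal phases. Their central charges agree by the uniqueness in
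Lemma \ref{lm:stokes}, so they coincide. The equality continues to $a=0$, and descends to $\scX$.
\end{proof}

\section{Coherent sheaves on the complete intersection}\label{sc:Y}

It remains to pass from $\scX$ to $Y$. Let $\Pi$ be the graded endomorphism ring of the tilting bundle $\bigoplus_{j=-Q}^{-1}\scO_V(j)$, and let $W=\sum_kp_kW_k$, a central element of degree $2$.
Consider the homotopy category of pairs $(P,\partial)$, where $P$ is a finitely generated graded projective $\Pi$-module and $\partial$ has degree one. For $\partial^2=0$ this is $\scX$.
For $\partial^2=W$ it is $D^b\coh Y$, by derived Kn\"orrer periodicity and tilting \cite{Is,Hi1,Hi2}.
Under this equivalence, the class of $P$ in $K(\bP)$ is $[\iota_*E]$, and $\scO_Y$ corresponds to a shift of the module $K$, which is killed by $W$.

A \emph{model} of $E\in D^b\coh Y$ is a representative $(P,\partial)$ with a second grading of $P$ by submodules, the \emph{level}, such that $\partial=\sum_{j\ge0}\partial_j$ with $\partial_j$ of level $1-2j$.
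Every object has a model, obtained by placing the even part of $P$ in level $0$ and the odd part in level $1$. The pair $\gr E=(P,\partial_0)$ is a bounded complex of projective modules, and defines an object of $\scX$.
By adding or removing the contractible factorizations $(1,W)$, we can replace $\gr E$ by any homotopy equivalent bounded complex. The spectral sequence of the level filtration gives
\begin{equation}\label{eq:semicont}
 \dim\Hom^k_Y(E,E')\le\dim\Hom^k_\scX(\gr E,\gr E').
\end{equation}

Let $\sigma=(Z,\scP)$ be a member of the family on $\scX$. It is of finite type, since this is true near $t=0$.

\begin{lemma}\label{lm:graded}
The HN filtration of a bounded complex comes from a filtration by bounded complexes.
\end{lemma}

\begin{proof}
The autoequivalences $\rho_c(P,\partial)=(P,c\,\partial)$, $c\in\bC^\times$, fix the induced stability conditions near $t=0$ and act trivially on $K(\scX)$. So they fix $\sigma$. They also fix every bounded complex $G$.
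Hence they permute the finitely many stable factors of $G$, and fix each of them, since $\bC^\times$ is divisible.

Let $A$ be such a factor, represented by a minimal pair $(P,\partial)$. There is an automorphism $\alpha$ of $P$ with $\alpha\partial=2\partial\alpha$, and its generalized eigenspaces make $A$ a bounded complex.
If $A$ is a subobject of the first HN factor, choose a non-zero map $A\to G$ which is homogeneous for the level. Its cone is a bounded complex with fewer stable factors, and we conclude by induction.
\end{proof}

The next argument is a graded form of Langton's elementary modifications \cite{La}.

\begin{proposition}\label{pr:langton}
Let $\scP_Y(\phi)$ consist of the objects having a model with $\gr E\in\scP(\phi)$. Then $(Z,\scP_Y)\in\Stab(Y)$, and the phases of any $E$ lie between the extreme phases of $\gr E$, for every model.
\end{proposition}

\begin{proof}
The vanishing of morphisms follows from \eqref{eq:semicont}. Given a model of $E$, use Lemma \ref{lm:graded} to write $P=A\oplus B$, where $A$ is a subcomplex of $\gr E$ representing the first HN factor.
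Raise the level of $B$ by two. This gives a new model, for which $B$ is a subcomplex of $\gr E$ with quotient $A$.

This modification increases neither the mass nor the range of phases, so only finitely many phases can occur. If the new extension does not split, then either the top phase drops, or the first HN factor becomes a proper subobject of $A$.
So after finitely many steps, either $\gr E$ is semistable or zero, or the extension splits at every further step. In the last case we reach a model with $\gr E=A\oplus B$, where the levels of $B$ exceed those of $A$ by more than one.
Then $A$ is preserved by $\partial$, and we get a triangle of objects with models whose graded objects are $A$ and $B$. Induction on the mass gives an HN filtration.

For the support property, note that the line bundles $\scO_Y(j)$, $0\le j<Q$, split-generate $D^b\coh Y$, and have models whose graded objects are supported on the zero section. By \eqref{eq:semicont} and the finite type property,
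$\dim\Hom^*(G,E)\le C_G\,m(\gr E)$ for these $G$, and hence for all $G$. For semistable $E$ this gives $|\chi(G,E)|\le C_G|Z(E)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Apply Proposition \ref{pr:langton} to the family of Proposition \ref{pr:laplace}, which is now unconditional. The central charge is \eqref{eq:Z}. The construction does not increase $\dd$, so the new family is continuous, and hence holomorphic. This proves (1).

Models are the same as bigraded factorizations of $zW$ on $V\times\bC_z$, with $\gr E$ and $E$ as the fibers at $z=0$ and $z=1$. So $\otimes\scO(1)$ acts on models, compatibly with both fibers.
For a model of $K$, the complex $\hom(K,E)$ is filtered by level, and its associated graded complex has finite-dimensional cohomology. It is thus filtered homotopy equivalent to a finite-dimensional complex.
The cone of the evaluation map is then a model of $T_{\scO_Y}E$ with graded object $T(\gr E)$. Now (2) follows from Propositions \ref{pr:laplace} and \ref{pr:twist}.

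For (3), choose $e$ such that $\scO_Y(e)$ is very ample. For $\Re\log t\ll0$, the functor $\otimes\scO_Y(e)$ moves phases by less than $1/2$. Let $A\to\scO_y$ be a stable subobject of the first HN factor of a skyscraper sheaf.
Its cone $B$ has phases at most $\phi(A)$. If a section of $\scO_Y(e)$ vanishes at $y$, then the corresponding map $A(-e)\to A$ factors through $B[-1]$, and is zero by comparison of phases.
Hence $A$ is supported at $y$. Since $A$ has only scalar endomorphisms and no self-extensions of negative degree, it is a shift of $\scO_y$. So $\scO_y$ is stable. Its phase is independent of $y$, because the skyscraper sheaves form a connected family of stable objects of one numerical class.
\end{proof}

\begin{thebibliography}{MMS}
\bibitem[ALT]{ALT} A.~Aravena, P.~Liu and J.~Tevelev, \emph{Gepner stability conditions on hypersurface categories}, arXiv:2611.05350.
\bibitem[As]{As} P.~Aspinwall, \emph{D-branes on Calabi-Yau manifolds}, arXiv:hep-th/0403166.
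\bibitem[Ba]{Ba} A.~Bayer, \emph{A short proof of the deformation property of Bridgeland stability conditions}, Math. Ann. 375 (2019).
\bibitem[BM]{BM} A.~Bayer and E.~Macr\`i, \emph{The space of stability conditions on the local projective plane}, Duke Math. J. 160 (2011).
\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BK]{BK} A.~Bondal and M.~Kapranov, \emph{Representable functors, Serre functors, and mutations}, Math. USSR-Izv. 35 (1990).
\bibitem[Br1]{Br1} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).
\bibitem[Br2]{Br2} T.~Bridgeland, \emph{Spaces of stability conditions}, arXiv:math/0611510.
\bibitem[Br3]{Br3} T.~Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).
\bibitem[Bro]{Bro} R.~Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. 235 (1978).
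\bibitem[CG]{CG} T.~Coates and A.~Givental, \emph{Quantum Riemann-Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).
\bibitem[Do]{Do} M.~Douglas, \emph{Dirichlet branes, homological mirror symmetry, and stability}, Proc. ICM (Beijing, 2002), Vol. III.
\bibitem[Go]{Go} V.~Golyshev, \emph{Riemann-Roch variations}, Izv. Math. 65 (2001).
\bibitem[HKK]{HKK} F.~Haiden, L.~Katzarkov and M.~Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017).
\bibitem[HJR]{HJR} D.~Halpern-Leistner, J.~Jiang and A.-A.~Robotis, \emph{Quasi-convergence of stability conditions}, Selecta Math., to appear.
\bibitem[Hi1]{Hi1} Y.~Hirano, \emph{Derived Kn\"orrer periodicity and Orlov's theorem for gauged Landau-Ginzburg models}, Compos. Math. 153 (2017).
\bibitem[Hi2]{Hi2} Y.~Hirano, \emph{Equivariant tilting modules, Pfaffian varieties and noncommutative matrix factorizations}, SIGMA 17 (2021).
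\bibitem[HR]{HR} K.~Hori and M.~Romo, \emph{Exact results in two-dimensional $(2,2)$ supersymmetric gauge theories with boundary}, arXiv:1308.2438.
\bibitem[Ho]{Ho} R.~P.~Horja, \emph{Hypergeometric functions and mirror symmetry in toric varieties}, arXiv:math/9912109.
\bibitem[Ik]{Ik} A.~Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math. J. 244 (2021).
\bibitem[Ir]{Ir} H.~Iritani, \emph{Quantum cohomology and periods}, Ann. Inst. Fourier 61 (2011).
\bibitem[Is]{Is} M.~U.~Isik, \emph{Equivalence of the derived category of a variety with a singularity category}, Int. Math. Res. Not. (2013).
\bibitem[La]{La} S.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
\bibitem[Li]{Li} C.~Li, \emph{A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.
\bibitem[Liu]{Liu} Y.~Liu, \emph{Stability conditions on product varieties}, J. Reine Angew. Math. 770 (2021).
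\bibitem[MMS]{MMS} E.~Macr\`i, S.~Mehrotra and P.~Stellari, \emph{Inducing stability conditions}, J. Algebraic Geom. 18 (2009).
\bibitem[OA1]{OA1} OpenAI, \emph{A Gepner stability condition on every smooth quintic threefold}, preprint (2026), github.com/openai/math.
\bibitem[OA2]{OA2} OpenAI, \emph{Prescribed large-volume charges on threefolds with trivial canonical bundle}, preprint (2026), github.com/openai/math.
\bibitem[Sa]{Sa} C.~Sabbah, \emph{Isomonodromic deformations and Frobenius manifolds}, Springer, 2007.
\bibitem[ST]{ST} P.~Seidel and R.~Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001).
\bibitem[TU]{TU} S.~Tanab\'e and K.~Ueda, \emph{Invariants of hypergeometric groups for Calabi-Yau complete intersections in weighted projective spaces}, Commun. Number Theory Phys. 7 (2013).
\bibitem[To]{To} Y.~Toda, \emph{Gepner point and strong Bogomolov-Gieseker inequalities for quintic 3-folds}, arXiv:1305.0345.
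\end{thebibliography}

\end{document}
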